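\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[unicode]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

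\title[$L^4$-Norms of Hecke Eigenfunctions on the Three-Sphere]{Weyl-Strength $L^4$-Norm Bounds for Hecke Eigenfunctions on the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Hecke eigenfunction of degree $n$ on $S^3$ has $L^4$-norm $O_{\e}(n^{1/12 + \e})$, which is one third of Sogge's exponent at the critical index. This follows from an essentially optimal bound for the twenty-fourth moment of these norms over a single Laplace eigenspace. In particular, the expected bound $O_{\e}(n^{\e})$ holds in every eigenspace outside a set of eigenfunctions of polynomially small density.

The proof compares moments of $L^4$-norms with moments of central $L$-values of holomorphic newforms of level $2$ and of a single weight. A refined decoupling argument reduces the problem to the fourth moment of a coherent state transform, which we then bound by means of ternary theta series.
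\end{abstract}

\maketitle

\section{Introduction}

\subsection{\texorpdfstring{$L^4$}{L4}-Norm Bounds for Hecke Eigenfunctions}

We study the $L^4$-norm problem for arithmetic eigenfunctions on the three-sphere. We view $S^3$ as the group of unit quaternions, equipped with its Haar probability measure, and we let $\HH_n$ be the space of spherical harmonics of degree $n$. Let $\OO = \Z^4 \cup (\Z + \frac{1}{2})^4$ be the Hurwitz order and let $R(m) \coloneqq \{\gamma/\sqrt{m} : \gamma \in \OO, \ |\gamma|^2 = m\}$. The left and right Hecke operators are
\[(T_m^{L} \Phi)(x) \coloneqq \frac{1}{24\sqrt{m}} \sum_{\gamma \in R(m)} \Phi(\gamma x), \qquad (T_m^{R} \Phi)(x) \coloneqq \frac{1}{24\sqrt{m}} \sum_{\gamma \in R(m)} \Phi(x \gamma).\]
We call $\Phi \in \HH_n$ a \emph{left Hecke eigenfunction} if $\|\Phi\|_2 = 1$, $T_1^L \Phi = \Phi$, and $\Phi$ is an eigenfunction of every $T_m^L$. We call it a \emph{Hecke eigenfunction} if the same also holds on the right. The operator $T_1^L$ is the projection onto functions invariant under $\OO^{\times}$, and every $T_m^L$ vanishes on its kernel. In particular, $n$ must be even.

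\begin{theorem}
\label{thm:individual}
Let $n$ be a positive even integer.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item Every Hecke eigenfunction $\Phi \in \HH_n$ satisfies
\[\|\Phi\|_4 \ll_{\e} n^{\frac{1}{12} + \e}.\]
\item Every left Hecke eigenfunction $\Phi \in \HH_n$ satisfies
\[\|\Phi\|_4 \ll_{\e} n^{\frac{1}{6} + \e}.\]
\end{enumerate}
\end{theorem}

For an arbitrary $L^2$-normalised element of $\HH_n$, Sogge's bound \cite{Sog88} reads $\|\Phi\|_4 \ll n^{1/4}$. The index $4$ is critical in dimension three: this bound is attained both by zonal harmonics, which concentrate at points, and by Gaussian beams, which concentrate along great circles. A power saving must therefore exclude both kinds of concentration at once. It cannot come from the sup-norm, since the bound $\|\Phi\|_{\infty} \leq \sqrt{n + 1}$ is attained by certain Hecke eigenfunctions (see Section \ref{sect:Hecke}), and interpolating it with $\|\Phi\|_2 = 1$ again gives the exponent $1/4$. Interpolating Theorem \ref{thm:individual} (1) instead gives
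\[\|\Phi\|_p \ll_{\e} \begin{dcases*}
n^{\frac{1}{3}\left(\frac{1}{2} - \frac{1}{p}\right) + \e} & if $2 \leq p \leq 4$,	\\
n^{\frac{1}{2} - \frac{5}{3p} + \e} & if $p \geq 4$.
\end{dcases*}\]

By analogy with the conjecture of Iwaniec and Sarnak \cite{IS95} for arithmetic surfaces, one expects that $\|\Phi\|_4 \ll_{\e} n^{\e}$ for every Hecke eigenfunction. We do not prove this for each individual eigenfunction, but we do prove it in a high moment over each eigenspace. Let $\EE_n$ denote the set of Hecke eigenfunctions in $\HH_n$, taken up to scalars, so that $|\EE_n| = n^2/144 + O(n)$.

\begin{theorem}
\label{thm:moment}
For every positive even integer $n$, we have that
\[\sum_{\Phi \in \EE_n} \|\Phi\|_4^{24} \ll_{\e} n^{2 + \e}.\]
\end{theorem}

Since $\|\Phi\|_4 \geq 1$, this is optimal up to the factor $n^{\e}$. It shows that for any $\eta > 0$, we have $\|\Phi\|_4 \leq n^{\eta}$ for all but $O_{\e}(n^{2 - 24\eta + \e})$ elements of $\EE_n$.

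\subsection{From \texorpdfstring{$L^4$}{L4}-Norms to Central \texorpdfstring{$L$}{L}-Values}

\subsubsection{An Inequality of Moments}

Let $\BB_k^{\ast}(2)$ denote the set of holomorphic newforms of weight $k$, level $2$, and trivial nebentypus, with first Fourier coefficient $1$. Their central values $L(1/2,g)$ are nonnegative \cite{Guo96}. Most of the paper is devoted to the following inequality.

\begin{theorem}
\label{thm:comparison}
For every positive even integer $n$ and every real $r > 2$, we have that
\[\sum_{\Phi \in \EE_n} \|\Phi\|_4^{8r} \ll_{r,\e} n^{\e} \Bigg(\sum_{g \in \BB_{2n + 2}^{\ast}(2)} L\left(\frac{1}{2},g\right)^r\Bigg)^2.\]
\end{theorem}

Theorem \ref{thm:moment} is the case $r = 3$, combined with a cubic moment bound of Ganguly, Humphries, Lin, and Nunes \cite{GHLN24}. The exponent $1/12$ thus reflects the Weyl bound $L(1/2,g) \ll_{\e} n^{1/3 + \e}$.

\subsubsection{An Outline of the Proof}

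A Hecke eigenfunction is a matrix coefficient formed from two Hecke eigenvectors $\phi_1,\phi_2$ in the irreducible representation of $S^3$ of dimension $n + 1$. Expanding each vector in coherent states writes $\Phi$ as a superposition of Gaussian beams. The beams are indexed by $S^2 \times S^2$, and their amplitudes form a product of a function on the first factor and a function on the second.

A refined decoupling argument bounds $\|\Phi\|_4^4$ by the largest density of beams through a point of $S^3$. The beams through a given point form the graph of a rotation of $S^2$, so this density is a correlation of two functions on $S^2$. By the Cauchy--Schwarz inequality, it is at most of order $(M(\phi_1) M(\phi_2))^{1/2}$, where $M(\phi)$ is the fourth moment of the coherent state transform of $\phi$. This step, Proposition \ref{prop:decoupling}, uses no arithmetic.

The quantity $M(\phi)$ is in turn governed by harmonic polynomials that do not involve the real part of a quaternion. The theta series of such a polynomial factors into unary and ternary theta series, and the Rallis inner product formula expresses the norms of the latter in terms of central $L$-values. Two applications of Bessel's inequality then bound the moments of $M(\phi)$ by those of $L(1/2,g)$. This is Proposition \ref{prop:theta}.

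\subsubsection{A Comparison with the Triple Product Approach}

One could instead expand $\Phi^2$ spectrally and apply the triple product formula. On $S^3$, this leads to a sum over pairs of newforms $g_1,g_2$ of \emph{equal} weight of products $L(1/2,f_1 \otimes f_1 \otimes g_1) L(1/2,f_2 \otimes f_2 \otimes g_2)$. One would then need to bound a moment of degree $8$ $L$-functions in a single weight, for all weights up to $2n + 2$. In effect, decoupling discards every weight but the largest. There the conductor drops, and the only $L$-functions that we need to estimate have degree $2$.

\subsection{Previous Results}

Hecke operators on spheres go back to Lubotzky, Phillips, and Sarnak \cite{LPS87}. The sup-norms of their eigenfunctions were studied by VanderKam \cite{Van97} on $S^2$, by Blomer and Michel \cite{BM13} on ellipsoids over number fields, and by Steiner \cite{Ste20} on $S^3$. Steiner also uses theta series, with the Lipschitz order in place of $\OO$. We know of no earlier power saving for the $L^4$-norms of Hecke eigenfunctions on $S^3$.

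More is known on arithmetic hyperbolic surfaces, where the critical index is $6$. Marshall \cite{Mar16} and Humphries and Khan \cite{HK25} obtained power savings for the $L^4$-norm, and Ki \cite{Ki23} proved the essentially optimal bound on the modular surface. Hou and Huang \cite{HH26} reduced Sogge's exponent at the critical index from $1/6$ to $5/36$ on compact surfaces. On compact arithmetic hyperbolic three-manifolds, the exponent $1/5$ at the subcritical index $10/3$ has been reduced to $9/50$ \cite{KN26}.

The closest antecedent of Proposition \ref{prop:theta} is the work of Blomer, Khan, and Young \cite{BKY13}, who use the Weyl bound to show that the fourth moment of a holomorphic Hecke eigenform of weight $k$ and level $1$ is $O_{\e}(k^{1/3 + \e})$. Our bound $M(\phi) \ll_{\e} n^{1/3 + \e}$ is the spherical counterpart. The idea of factoring quaternary theta series into unary and ternary ones and then applying the Rallis inner product formula is taken from Nelson's work on quantum variance \cite{Nel16}.

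Refined decoupling is due to Guth, Iosevich, Ou, and Wang \cite{GIOW20}, and independently to Du and Zhang. It was extended to manifolds by Iosevich, Liu, and Xi \cite{ILX22}; see \cite{CLPY25} for a weighted formulation. Section \ref{sect:decoupling} adapts their induction on scales to exact Gaussian beams, starting only from the theorem of Bourgain and Demeter \cite{BD15}.

\subsection{Improvements}

Suppose that $L(1/2,g) \ll k^{\vartheta}$ for all $g \in \BB_k^{\ast}(2)$. Taking $r$ large in Theorem \ref{thm:comparison} then gives $\|\Phi\|_4 \ll_{\e} n^{\vartheta/4 + \e}$ for every $\Phi \in \EE_n$. Thus any sub-Weyl bound in the weight aspect would improve Theorem \ref{thm:individual}, and the Lindel\"{o}f hypothesis for these degree $2$ central values alone implies that $\|\Phi\|_4 \ll_{\e} n^{\e}$. In the other direction, Theorem \ref{thm:comparison} does not depend on the cubic moment: with $r$ close to $2$, the standard second moment bound already gives the exponent $1/8$.

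Proposition \ref{prop:decoupling} is sharp up to $n^{\e}$ for a single Gaussian beam, so an improvement at that step would need further information about Hecke eigenvectors.

\section{Matrix Coefficients}

\subsection{Hecke Eigenfunctions}
\label{sect:Hecke}

Let $(\rho,V_n)$ be the irreducible unitary representation of $S^3$ of dimension $d \coloneqq n + 1$. For $u_1,u_2 \in V_n$, define
\[\Phi_{u_1,u_2}(x) \coloneqq \sqrt{d} \, \langle \rho(x) u_1, u_2 \rangle.\]
These functions span $\HH_n$, and Schur orthogonality states that
\begin{equation}
\label{eqn:Schur}
\langle \Phi_{u_1,u_2}, \Phi_{w_1,w_2} \rangle = \langle u_1,w_1 \rangle \langle w_2,u_2 \rangle.
\end{equation}

Let $n \geq 2$ be even, so that $V_n$ has an invariant real structure. The operators
\[T_m \coloneqq \frac{1}{24\sqrt{m}} \sum_{\gamma \in R(m)} \rho(\gamma)\]
are real and selfadjoint, commute with each other, and vanish on the orthogonal complement of the $\OO^{\times}$-invariant subspace $T_1 V_n$. Let $\BB_n$ be an orthonormal basis of $T_1 V_n$ consisting of real joint eigenvectors, with $T_m \phi = \lambda_{\phi}(m) \phi$.

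\begin{lemma}[Eichler \cite{Eic73}]
\label{lem:Eichler}
The map
\[\phi \mapsto f_{\phi}(z) \coloneqq \sum_{m = 1}^{\infty} \lambda_{\phi}(m) m^{\frac{n + 1}{2}} e(mz)\]
is a bijection from $\BB_n$ onto $\BB_{n + 2}^{\ast}(2)$.
\end{lemma}

In particular, $|\BB_n| = n/12 + O(1)$, and the joint eigenspaces in $T_1 V_n$ are lines. We have $T_m^R \Phi_{u_1,u_2} = \Phi_{T_m u_1,u_2}$ and $T_m^L \Phi_{u_1,u_2} = \Phi_{u_1,T_m u_2}$. It follows that the left Hecke eigenfunctions are the functions $\Phi_{u,\phi}$ with $\|u\| = 1$ and $\phi \in \BB_n$, and that
\begin{equation}
\label{eqn:En}
\EE_n = \{\Phi_{\phi_1,\phi_2} : \phi_1,\phi_2 \in \BB_n\}.
\end{equation}
All of these functions are bounded by $\sqrt{d}$, and $\Phi_{\phi,\phi}(1) = \sqrt{d}$.

\subsection{Gaussian Beams}

For a quaternion $x = x_0 + x_1 \qi + x_2 \qj + x_3 \qk$, we write $[x] \coloneqq x_0 + ix_1$ and $\Im(x) \coloneqq (x_1,x_2,x_3)$. We identify the pure quaternions with $\R^3$. Let $v \in V_n$ be a unit highest weight vector, so that $\langle \rho(x) v, v \rangle = [x]^n$. The coherent state transform of a unit vector $u \in V_n$ and its fourth moment are
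\[\alpha_u(a) \coloneqq \sqrt{d} \, \langle u, \rho(a) v \rangle, \qquad M(u) \coloneqq \int_{S^3} |\alpha_u(a)|^4 \, da.\]
As $\|\alpha_u\|_2 = 1$ and $\|\alpha_u\|_{\infty} \leq \sqrt{d}$, we have that
\begin{equation}
\label{eqn:Mtrivial}
1 \leq M(u) \leq d.
\end{equation}
By \eqref{eqn:Schur}, $u = \sqrt{d} \int_{S^3} \alpha_u(a) \rho(a) v \, da$, and therefore
\begin{equation}
\label{eqn:beams}
\Phi_{u_1,u_2}(x) = d^{3/2} \int_{S^3} \int_{S^3} \alpha_{u_1}(a) \overline{\alpha_{u_2}(b)} \, [b^{-1} x a]^n \, da \, db.
\end{equation}

We always write $\xi \coloneqq a \qi a^{-1}$ and $\eta \coloneqq b \qi b^{-1}$. These are points of $S^2$, uniformly distributed when $a$ and $b$ are. Define
\[\Delta(x;\xi,\eta) \coloneqq |x \xi x^{-1} - \eta|.\]
If $p = b^{-1} x a$, then $\Delta(x;\xi,\eta) = |p\qi - \qi p| = 2(p_2^2 + p_3^2)^{1/2}$. Hence
\begin{equation}
\label{eqn:Gaussian}
\left|[b^{-1} x a]^n\right| = \left(1 - \frac{\Delta(x;\xi,\eta)^2}{4}\right)^{\frac{n}{2}} \leq \exp\left(-\frac{n \Delta(x;\xi,\eta)^2}{8}\right).
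\end{equation}

We next show that nearly parallel beams behave like plane waves on a suitable box. Given $K \geq 2$ and $K^4 n^{-1/2} \leq \beta \leq 1$, set
\begin{equation}
\label{eqn:box}
\ell \coloneqq \frac{K^3}{n\beta^2}, \qquad Q \coloneqq [-\ell,\ell] \times [-\beta\ell,\beta\ell]^2, \qquad q(t) \coloneqq \frac{\cos t_1 + \qi \sin t_1 + t_2 \qj + t_3 \qk}{\sqrt{1 + t_2^2 + t_3^2}}.
\end{equation}
Note that $\ell \leq K^{-5}$ and $\beta\ell \leq K^{-1} n^{-1/2}$.

\begin{lemma}
\label{lem:planewave}
Let $a,b,x \in S^3$, suppose that $|\xi - \qi| \ll \beta$, and let $K$ be sufficiently large.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item For $t \in Q$, we have that $\Delta(xq(t);\xi,\eta) = \Delta(x;\xi,\eta) + O(K^{-1} n^{-1/2})$.
\item If $\Delta(x;\xi,\eta) \leq Kn^{-1/2}$, then $[b^{-1} x q(t) a]^n = e^{in \xi \cdot t} A(t)$, where for $t \in Q$ and every multi-index $\kappa$,
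\[\partial^{\kappa} A(t) \ll_{\kappa} \ell^{-\kappa_1} (\beta\ell)^{-\kappa_2 - \kappa_3}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $q(t) = \cos t_1 + \qi \sin t_1 + O(\beta\ell)$. Conjugation by the main term is a rotation about $\qi$ through the angle $2t_1$, which moves $\xi$ by $O(\beta\ell)$. This proves (1).

For (2), let $p = b^{-1} x a$, and write $y^{\perp} \coloneqq y_2 \qj + y_3 \qk$ for a quaternion $y$. For any quaternion $q$,
\[[b^{-1} x q a] = [p] [a^{-1} q a] + [p^{\perp} (a^{-1} q a)^{\perp}].\]
Here $[a^{-1} q a] = q_0 + i \xi \cdot \Im(q)$. The last term is an $\R$-linear function of $\Im(q)$ that vanishes at $\xi$ and has norm at most $|p^{\perp}| = \Delta(x;\xi,\eta)/2 \leq K^{-3} \beta$. Since $|[p]| \geq 1/2$, it follows that
\[[b^{-1} x q a] = [p] \left(q_0 + (i\xi + \nu) \cdot \Im(q)\right)\]
for some $\nu \in \C^3$ with $\nu \cdot \xi = 0$ and $|\nu| \ll K^{-3} \beta$. In particular, $\nu_1 = \nu \cdot (\qi - \xi) \ll K^{-3} \beta^2$. We also have $1 - \xi_1 \ll \beta^2$ and $\xi_2,\xi_3 \ll \beta$. Taking $q = q(t)$ gives
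\[[b^{-1} x q(t) a] = \frac{[p] e^{it_1} (1 + E(t))}{\sqrt{1 + t_2^2 + t_3^2}},\]
where
\[E(t) \coloneqq e^{-it_1} \big((i(\xi_1 - 1) + \nu_1) \sin t_1 + (i\xi_2 + \nu_2) t_2 + (i\xi_3 + \nu_3) t_3\big).\]

Now let $t$ range over the complex polydisc $|t_1| \leq 2\ell$, $|t_2|,|t_3| \leq 2\beta\ell$. There $E(t) \ll \beta^2 \ell$, and more precisely,
\[E(t) = i \xi \cdot t - it_1 + O\left(\beta^2 \ell^2 + K^{-3} \beta^2 \ell\right).\]
As $n\beta^2\ell = K^3$ and $\ell \leq K^{-5}$, the error term is $O(1/n)$, and so are $E(t)^2$ and $t_2^2 + t_3^2$. Thus $[b^{-1} x q(t) a] = [p] \exp(i\xi \cdot t + O(1/n))$. The function $A$ is therefore holomorphic and bounded on the polydisc, and Cauchy's estimates give (2).
\end{proof}

\section{Refined Decoupling for Matrix Coefficients}
\label{sect:decoupling}

In this section, we prove the following bound for arbitrary vectors.

\begin{proposition}
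\label{prop:decoupling}
For all unit vectors $u_1,u_2 \in V_n$, we have that
\[\|\Phi_{u_1,u_2}\|_4^4 \ll_{\e} n^{\e} M(u_1)^{1/2} M(u_2)^{1/2}.\]
\end{proposition}

The external input is the $\ell^2$ decoupling theorem for the sphere in $\R^3$.

\begin{lemma}[Bourgain--Demeter {\cite[Theorem 1.1]{BD15}}]
\label{lem:BD}
Let $C \geq 1$, $0 < \varsigma \leq 1$, and $n > 0$. Let $(\xi_j)$ be a finite family of points of $S^2$, at most $C$ of which lie in any ball of radius $\varsigma$. Let $G_j$ be Schwartz functions on $\R^3$ whose Fourier transforms are supported in the sets
\[\left\{n\zeta : \big||\zeta| - 1\big| \leq C\varsigma^2, \ |\zeta - \xi_j| \leq C\varsigma\right\}.\]
Then
\[\Big\|\sum_j G_j\Big\|_4^2 \ll_{C,\e} \varsigma^{-\e} \sum_j \|G_j\|_4^2.\]
\end{lemma}

We normalise the Fourier transform so that $e^{i\zeta \cdot t}$ has frequency $\zeta$.

\subsection{A Multiscale Decomposition}

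Fix $0 < \e < 1/10$, on which implied constants in this section may depend. We may assume that $n$ is large. Let $K \coloneqq \lceil n^{\e} \rceil$, let $J$ be the largest integer for which $K^{-J} \geq K^3 n^{-1/2}$, and let $\delta \coloneqq K^{-J}$. Then
\[0 \leq J \leq \frac{1}{2\e}, \qquad K^3 n^{-1/2} \leq \delta < K^4 n^{-1/2}.\]

For $0 \leq j \leq J$, cut each face of the cube $[-1,1]^3$ into $K^{2j}$ congruent squares and project radially. This gives nested partitions $\PP_j$ of $S^2$ into cells of diameter $\asymp K^{-j}$ and area $\asymp K^{-2j}$. We fix a point $\xi_{\sigma}$ in each cell $\sigma$, and we let $\TT_j$ be the set of products $\sigma_1 \times \sigma_2$ with $\sigma_1,\sigma_2 \in \PP_j$. For $\tau \in \TT_j$, let $\Phi_{\tau}$ be the part of the integral \eqref{eqn:beams} for which $(\xi,\eta) \in \tau$.

For $\sigma \in \PP_J$ and $\omega = \sigma_1 \times \sigma_2 \in \TT_J$, define
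\[m_i(\sigma) \coloneqq \int\limits_{a \qi a^{-1} \in \sigma} |\alpha_{u_i}(a)|^2 \, da, \qquad m_{\omega} \coloneqq m_1(\sigma_1) m_2(\sigma_2), \qquad W_{\omega}(x) \coloneqq \left(1 + \frac{\Delta(x;\xi_{\sigma_1},\xi_{\sigma_2})}{\delta}\right)^{-3},\]
so that $\sum_{\omega} m_{\omega} = 1$. For $\tau \in \TT_j$, the density at $x$ of the beams in $\tau$ is measured by
\[D_{\tau}(x) \coloneqq \sum_{\substack{\omega \in \TT_J \\ \omega \subseteq \tau}} \left(\delta^{-2} m_{\omega} W_{\omega}(x) + \delta^4\right).\]
The term $\delta^4$ serves only to ensure that $D_{\tau} \geq n^{-2}$. We shall iterate the quantity
\[I_j \coloneqq \sum_{\tau \in \TT_j} \int_{S^3} \frac{|\Phi_{\tau}(x)|^4}{D_{\tau}(x)} \, dx.\]

\begin{lemma}
\label{lem:base}
We have that $I_J \ll K^{48}$.
\end{lemma}

\begin{proof}
Let $\omega \in \TT_J$. As $(\xi,\eta)$ varies in $\omega$, the quantity $\Delta(x;\xi,\eta)$ varies by $O(\delta)$. Since $n\delta^2 \geq 1$, \eqref{eqn:Gaussian} shows that each beam in $\Phi_{\omega}$ is $O(W_{\omega}(x))$. The Cauchy--Schwarz inequality then gives
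\[\Phi_{\omega}(x) \ll n^{3/2} \delta^2 m_{\omega}^{1/2} W_{\omega}(x).\]
As $x \xi_{\sigma_1} x^{-1}$ is uniformly distributed on $S^2$, we have $\int_{S^3} W_{\omega}(x)^3 \, dx \ll \delta^2$. Therefore
\[\int_{S^3} \frac{|\Phi_{\omega}(x)|^4}{D_{\omega}(x)} \, dx \ll n^6 \delta^{10} m_{\omega} \int_{S^3} W_{\omega}(x)^3 \, dx \ll (n\delta^2)^6 m_{\omega} \leq K^{48} m_{\omega}.\]
Summing over $\omega$ completes the proof.
\end{proof}

\subsection{Passing Between Consecutive Scales}

\begin{lemma}
\label{lem:step}
For $0 \leq j < J$, we have that $I_j \ll n^{\e^2} I_{j + 1} + 1$.
\end{lemma}

\begin{proof}
Let $\beta \coloneqq K^{-j} \geq K^4 n^{-1/2}$ and use the notation \eqref{eqn:box}. Fix $\tau = \sigma_1 \times \sigma_2 \in \TT_j$, and let $\tau' = \sigma_1' \times \sigma_2'$ run over the $K^4$ elements of $\TT_{j + 1}$ contained in $\tau$. We may assume that $\xi_{\sigma_1} = \qi$. Indeed, if $\xi_{\sigma_1} = c \qi c^{-1}$, we use $c q(t) c^{-1}$ in place of $q(t)$ below and apply Lemma \ref{lem:planewave} with $(x,a)$ replaced by $(xc,c^{-1}a)$.

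Let $\chi_0$ be a fixed nonzero nonnegative smooth function supported in $[-1,1]^3$, and let $\chi(t) \coloneqq \chi_0(t_1/\ell,t_2/(\beta\ell),t_3/(\beta\ell))$. Fix $x \in S^3$ and consider the functions
\[G_{\tau'}(t) \coloneqq \chi(t) \Phi_{\tau'}(xq(t)), \qquad t \in \R^3.\]
We make two modifications to each $G_{\tau'}$.

First, we discard the beams with $\Delta(x;\xi,\eta) > Kn^{-1/2}$. By Lemma \ref{lem:planewave} (1) and \eqref{eqn:Gaussian}, each of these is $O(e^{-K^2/32})$ on $Q$. If any beam in $\tau'$ remains, then $\sigma_2'$ lies within $O(\beta/K)$ of $x \xi_{\sigma_1'} x^{-1}$, because $Kn^{-1/2} \leq \beta/K$. Thus for each $\sigma_1'$, only $O(1)$ cells $\sigma_2'$ survive.

Second, by Lemma \ref{lem:planewave} (2), each remaining beam contributes $e^{in\xi \cdot t} \chi(t) A(t)$, and $\chi A$ has bounded derivatives of every order once $Q$ is rescaled to $[-1,1]^3$. We smoothly truncate the Fourier transform of $\chi A$ to the box
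\[|\zeta_1| \leq \frac{K}{\ell} = \frac{n\beta^2}{K^2}, \qquad |\zeta_2|,|\zeta_3| \leq \frac{K}{\beta\ell} = \frac{n\beta}{K^2}.\]
This changes $\chi A$ by $O_N(K^{-N} |Q|^{1/4})$ in $L^4(\R^3)$ for any $N$. For $\zeta$ in this box, the bounds $\xi_2,\xi_3 \ll \beta$ imply that
\[\left|\xi + \frac{\zeta}{n}\right| = 1 + O\left(\frac{\beta^2}{K^2}\right), \qquad \xi + \frac{\zeta}{n} = \xi_{\sigma_1'} + O\left(\frac{\beta}{K}\right).\]

The coefficients in \eqref{eqn:beams} have total mass at most $d^{3/2}$, so the two modifications change each $G_{\tau'}$ by $O(n^{-100} |Q|^{1/4})$ in $L^4(\R^3)$. The modified functions that are nonzero satisfy the hypotheses of Lemma \ref{lem:BD} with $\varsigma = \beta/K \geq n^{-1/2}$ and an absolute constant $C$. We conclude that
\[\Big\|\sum_{\tau'} G_{\tau'}\Big\|_4^4 \ll n^{\e^2} \Big(\sum_{\tau'} \|G_{\tau'}\|_4^2\Big)^2 + n^{-10} |Q| \leq n^{\e^2} D_{\tau}(x) \sum_{\tau'} \frac{\|G_{\tau'}\|_4^4}{D_{\tau'}(x)} + n^{-10} |Q|,\]
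where the last step uses the Cauchy--Schwarz inequality and the identity $D_{\tau} = \sum_{\tau'} D_{\tau'}$.

By Lemma \ref{lem:planewave} (1), we have $W_{\omega}(xq(t)) \asymp W_{\omega}(x)$ for all $t \in Q$ and $\omega \subseteq \tau$. The same therefore holds for $D_{\tau}$ and for each $D_{\tau'}$. Dividing by $D_{\tau}(x) \geq n^{-2}$, we obtain
\[\int_Q \chi(t)^4 \frac{|\Phi_{\tau}(xq(t))|^4}{D_{\tau}(xq(t))} \, dt \ll n^{\e^2} \sum_{\tau'} \int_Q \chi(t)^4 \frac{|\Phi_{\tau'}(xq(t))|^4}{D_{\tau'}(xq(t))} \, dt + n^{-8} |Q|.\]
We integrate over $x \in S^3$, remove $q(t)$ by the right invariance of Haar measure, and divide by $\int_Q \chi(t)^4 \, dt \asymp |Q|$. The lemma follows upon summing over the $O(n^2)$ choices of $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decoupling}]
Since $J \leq 1/(2\e)$, Lemmata \ref{lem:base} and \ref{lem:step} give $I_0 \ll n^{49\e}$. As $|\TT_0| = 36$, it follows that
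\[\|\Phi_{u_1,u_2}\|_4^4 \ll n^{49\e} \sup_{x \in S^3} \sum_{\omega \in \TT_J} \left(\delta^{-2} m_{\omega} W_{\omega}(x) + \delta^4\right).\]
The terms $\delta^4$ contribute $O(1)$ to the sum, which is acceptable by \eqref{eqn:Mtrivial}. For fixed $x$, the matrix $(W_{\sigma_1 \times \sigma_2}(x))_{\sigma_1,\sigma_2 \in \PP_J}$ has bounded row and column sums, because conjugation by $x$ is an isometry of $S^2$. Hence by Schur's test,
\[\sum_{\omega \in \TT_J} \delta^{-2} m_{\omega} W_{\omega}(x) \ll \prod_{i = 1}^{2} \Big(\delta^{-2} \sum_{\sigma \in \PP_J} m_i(\sigma)^2\Big)^{1/2}.\]
Each cell has area $O(\delta^2)$, so the Cauchy--Schwarz inequality gives $\delta^{-2} \sum_{\sigma} m_i(\sigma)^2 \ll M(u_i)$.
\end{proof}

\section{Theta Series}
\label{sect:theta}

We now bound $M(\phi)$ for Hecke eigenvectors. Throughout this section, $n \geq 2$ is even and $k \coloneqq n + 2$.

\begin{proposition}
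\label{prop:theta}
For every real $r > 2$, we have that
\[\sum_{\phi \in \BB_n} M(\phi)^r \ll_{r,\e} n^{\e} \sum_{g \in \BB_{2n + 2}^{\ast}(2)} L\left(\frac{1}{2},g\right)^r.\]
\end{proposition}

\subsection{A Spectral Expansion}

We regard elements of $\HH_n$ as homogeneous harmonic polynomials on $\R^4$. Let $\HH_n^0$ be the subspace of those that depend only on $\Im(x)$. Under the conjugation action $(g \cdot \psi)(x) \coloneqq \psi(g^{-1} x g)$ of $S^3$, this space is irreducible of dimension $2n + 1$, and we use it as our model of $V_{2n}$. Thus $\BB_{2n} \subset \HH_n^0$, and Lemma \ref{lem:Eichler} attaches to each $\psi \in \BB_{2n}$ a newform $f_{\psi} \in \BB_{2n + 2}^{\ast}(2)$.

\begin{lemma}
\label{lem:Mexpansion}
For $\phi \in \BB_n$, we have that
\[M(\phi) = \frac{d^2}{2n + 1} \sum_{\psi \in \BB_{2n}} |\langle \psi, \Phi_{\phi,\phi} \rangle|^2.\]
\end{lemma}

\begin{proof}
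The vector $v \otimes v$ generates the unique irreducible subrepresentation of $V_n \otimes V_n$ of dimension $2n + 1$. Let $\Pi$ be the orthogonal projection onto it. By Schur orthogonality,
\[M(\phi) = d^2 \int_{S^3} |\langle \phi \otimes \phi, \rho(a) v \otimes \rho(a) v \rangle|^2 \, da = \frac{d^2}{2n + 1} \|\Pi(\phi \otimes \phi)\|^2.\]
The map $u_1 \otimes u_2 \mapsto \Phi_{u_1,\overline{u_2}}$ is an isometry from $V_n \otimes V_n$ onto $\HH_n$ that carries the diagonal action to conjugation. It therefore maps the image of $\Pi$ onto $\HH_n^0$. As $\phi$ is real, it sends $\phi \otimes \phi$ to $\Phi_{\phi,\phi}$. Finally, $\Phi_{\phi,\phi}$ is invariant under conjugation by $\OO^{\times}$, so its projection to $\HH_n^0$ lies in the span of $\BB_{2n}$.
\end{proof}

\subsection{Quaternary and Ternary Theta Series}

For every $P \in \HH_n$, we have the identity
\begin{equation}
\label{eqn:quaternary}
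\sum_{\gamma \in \OO} P(\gamma) e(|\gamma|^2 z) = 24\sqrt{d} \sum_{\phi \in \BB_n} \langle P, \Phi_{\phi,\phi} \rangle f_{\phi}(z).
\end{equation}
Indeed, for $P = \Phi_{u_1,u_2}$, the $m$-th coefficient on the left is $24\sqrt{d} \, m^{(n + 1)/2} \langle T_m u_1, u_2 \rangle$, and \eqref{eqn:quaternary} follows from \eqref{eqn:Schur} upon diagonalising $T_m$.

If $P = \psi \in \HH_n^0$, the left-hand side of \eqref{eqn:quaternary} equals $\theta_0 h_{\psi,0} + \theta_1 h_{\psi,1}$, where for $j \in \{0,1\}$,
\[\theta_j(z) \coloneqq \sum_{m \in \Z + \frac{j}{2}} e(m^2 z), \qquad h_{\psi,j}(z) \coloneqq \sum_{w \in \left(\Z + \frac{j}{2}\right)^3} \psi(w) e(|w|^2 z).\]
The product $\theta_0 h_{\psi,0}$ is a theta series of $\Z^4$ and hence is a cusp form of weight $k$ for $\Gamma_0(4)$. By \eqref{eqn:quaternary}, so is $\theta_1 h_{\psi,1}$.

Write $y \coloneqq \Im(z)$, $\Theta_j(z) \coloneqq y^{1/4} |\theta_j(z)|$, and $\hgt(z) \coloneqq \max_{\gamma \in \SL_2(\Z)} \Im(\gamma z)$. By the classical transformation laws, each $\Theta_j$ is positive and $\Gamma_0(4)$-invariant, while $\Theta_0^2 + \Theta_1^2$ is $\SL_2(\Z)$-invariant. Estimating on the standard fundamental domain gives
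\begin{equation}
\label{eqn:thetabound}
\Theta_j(z)^2 \ll \hgt(z)^{1/2}.
\end{equation}

We work in the Hilbert space of functions on the upper half-plane $\Hb$ that transform unitarily with weight $k$ under $\Gamma_0(4)$ and are square-integrable on $\Gamma_0(4) \backslash \Hb$ with respect to the hyperbolic measure $\mu$. In this space, define
\[F_{\phi} \coloneqq \frac{y^{k/2} f_{\phi}}{\|y^{k/2} f_{\phi}\|}, \qquad H_{\psi,j} \coloneqq \frac{y^{k/2} \theta_j h_{\psi,j}}{\Theta_j}.\]
The functions $F_{\phi}$ are orthonormal. The Rankin--Selberg method and the lower bound of Hoffstein and Lockhart \cite{HL94} give
\begin{equation}
\label{eqn:fnorm}
\|y^{k/2} f_{\phi}\|^2 \asymp \frac{\Gamma(k)}{(4\pi)^k} L(1,\ad f_{\phi}) \gg_{\e} k^{-\e} \frac{\Gamma(k)}{(4\pi)^k}.
\end{equation}
Since $H_{\psi,j} \overline{H_{\psi',j}} = y^{k - 1/2} h_{\psi,j} \overline{h_{\psi',j}}$, the inner products of the functions $H_{\psi,j}$ are the Petersson inner products of the cusp forms $h_{\psi,j}$ of weight $k - 1/2$.

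\begin{lemma}
\label{lem:Rallis}
For each $j \in \{0,1\}$, the functions $H_{\psi,j}$ with $\psi \in \BB_{2n}$ are pairwise orthogonal, and
\[\|H_{\psi,j}\|^2 \ll \frac{\Gamma(k)}{(4\pi)^k} L\left(\frac{1}{2},f_{\psi}\right).\]
\end{lemma}

\begin{proof}
We first state the two facts about the theta correspondence that we need. Let $\mathbf{H}$ be the special orthogonal group of the space $\Q^3$ of pure rational quaternions, and let $\Omega$ be the Weil representation of $\widetilde{\SL}_2(\A) \times \mathbf{H}(\A)$ on the Schwartz functions on $\A^3$. Let $\pi$ be an infinite-dimensional irreducible automorphic representation of $\mathbf{H}(\A)$. Take $F = \bigotimes_v F_v \in \pi$ and $\varphi = \bigotimes_v \varphi_v$, where for each odd prime $p$, $F_p$ is a unit spherical vector and $\varphi_p$ is the indicator function of $\Z_p^3$. The theta lift is
\[\theta(\varphi,F)(s) \coloneqq \int_{\mathbf{H}(\Q) \backslash \mathbf{H}(\A)} \sum_{w \in \Q^3} (\Omega(s,g) \varphi)(w) \overline{F(g)} \, dg.\]
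First, the lift commutes with the Hecke operators at odd primes \cite{Wal80}, so lifts of representations with different Hecke eigenvalues at these primes are orthogonal. Second, the Rallis inner product formula states that
\begin{equation}
\label{eqn:Rallis}
\|\theta(\varphi,F)\|^2 = c L^{(2)}\left(\frac{1}{2},\pi\right) \prod_{v \in \{2,\infty\}} \int_{\mathbf{H}(\Q_v)} \langle \Omega(g) \varphi_v, \varphi_v \rangle \overline{\langle \pi(g) F_v, F_v \rangle} \, dg.
\end{equation}
Here $L^{(2)}$ is the standard $L$-function with the factors at $2$ and $\infty$ omitted, and $c > 0$ depends only on the normalisation of measures. See \cite{GQT14,Yam14} for the general formula and \cite{BS94,Nel16} for the setting of quaternion algebras.

As $\OO$ has class number one, $\mathbf{H}(\Q) \backslash \mathbf{H}(\A) / \widehat{\OO}^{\times} = \OO^{\times} \backslash S^3$. We take $F(g) \coloneqq \sqrt{2n + 1} \langle g \cdot \psi, \psi \rangle$. This is a unit vector in the representation $\pi$ that corresponds to $f_{\psi}$. We take $\varphi_{\infty}(w) \coloneqq \psi(w) e^{-2\pi |w|^2}$, and we take $\varphi_2$ to be the indicator function of $(\Z_2 + j/2)^3$. The latter set consists of the imaginary parts of the elements of $\OO \otimes \Z_2$ of reduced trace $j$, so the finite part of $\varphi$ is invariant under $\widehat{\OO}^{\times}$.

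In classical coordinates, the theta kernel at $(z,g)$ is $y^{k/2 - 1/4} h_{g \cdot \psi,j}(z)$. Expanding $g \cdot \psi$ in an orthonormal basis of $\HH_n^0$ and using Schur orthogonality, we see that $\theta(\varphi,F)$ corresponds to $(2n + 1)^{-1/2} y^{k/2 - 1/4} h_{\psi,j}$. The finite part of $\varphi$ does not depend on $n$ or $\psi$, so adelic and classical inner products agree up to an absolute constant. The orthogonality assertion now follows from strong multiplicity one.

Both groups in \eqref{eqn:Rallis} are compact. The integral at $2$ is therefore $O(1)$, and the omitted Euler factor at $2$ is $(1 \pm 1/2)^{-1}$. By Schur orthogonality, the integral at $\infty$ is a constant multiple of $\|\varphi_{\infty}\|^2/(2n + 1)$. Thus $\|H_{\psi,j}\|^2 \ll L(1/2,f_{\psi}) \|\varphi_{\infty}\|^2$. Finally, $\psi$ has norm $1$ in $L^2(S^3)$ and does not depend on $x_0$, so
\[\|\varphi_{\infty}\|^2 = 2 \int_{\R^4} |\psi(x)|^2 e^{-4\pi |x|^2} \, dx = 4\pi^2 \int_{0}^{\infty} t^{2n + 3} e^{-4\pi t^2} \, dt = 2\pi^2 \frac{\Gamma(k)}{(4\pi)^k}.\qedhere\]
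\end{proof}

Since $\Theta_j$ is unbounded, we also need to control the mass of $F_{\phi}$ near the cusps.

\begin{lemma}
\label{lem:cusp}
For $\phi \in \BB_n$ and $Y \geq 1/2$, we have that
\[\int\limits_{\substack{\Gamma_0(4) \backslash \Hb \\ \hgt(z) \geq Y}} |F_{\phi}(z)|^2 \, d\mu(z) \ll_{\e} \frac{k^{\e}}{Y}.\]
\end{lemma}

\begin{proof}
We may suppose that $Y \geq 2$. The region $\hgt(z) \geq Y$ in $\Gamma_0(2) \backslash \Hb$ is covered by the strip $0 \leq \Re(z) \leq 1$, $y \geq Y/2$ together with its image under the Fricke involution, which preserves $|F_{\phi}|$. By Parseval's identity and Deligne's bound, the integral of $y^k |f_{\phi}|^2$ over this strip is
\[(4\pi)^{1 - k} \int_{0}^{\infty} t^{k - 2} e^{-t} \sum_{m \leq \frac{t}{2\pi Y}} \lambda_{\phi}(m)^2 \, dt \ll_{\e} \frac{\Gamma(k + \e)}{(4\pi)^k Y}.\]
The result follows from \eqref{eqn:fnorm}.
\end{proof}

\subsection{Moments of \texorpdfstring{$M(\phi)$}{M}}

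\begin{proof}[Proof of Proposition \ref{prop:theta}]
We take $P = \psi \in \BB_{2n}$ in \eqref{eqn:quaternary}, multiply by $y^{k/2}$, and pair with $F_{\phi}$. This gives
\[24\sqrt{d} \, \|y^{k/2} f_{\phi}\| \langle \psi, \Phi_{\phi,\phi} \rangle = \sum_{j = 0}^{1} \langle \Theta_j H_{\psi,j}, F_{\phi} \rangle.\]
Write $L_{\psi} \coloneqq L(1/2,f_{\psi})$. Let $E_{\psi,j} \coloneqq H_{\psi,j}/\|H_{\psi,j}\|$, with $E_{\psi,j} \coloneqq 0$ if $H_{\psi,j} = 0$. Lemmata \ref{lem:Mexpansion} and \ref{lem:Rallis} and the bound \eqref{eqn:fnorm} then show that
\begin{equation}
\label{eqn:Mbound}
M(\phi) \ll_{\e} n^{\e} \sum_{j = 0}^{1} \sum_{\psi \in \BB_{2n}} L_{\psi} |\langle \Theta_j E_{\psi,j}, F_{\phi} \rangle|^2.
\end{equation}

Fix $j$. For $Y \in \{1/2,1,2,4,\ldots\}$, let $1_Y$ be the indicator function of the set where $Y \leq \hgt(z) < 2Y$, and define
\[c_Y(\phi,\psi) \coloneqq \langle 1_Y \Theta_j E_{\psi,j}, F_{\phi} \rangle,\]
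so that $\langle \Theta_j E_{\psi,j}, F_{\phi} \rangle = \sum_Y c_Y(\phi,\psi)$. We apply Bessel's inequality once for the system $(E_{\psi,j})_{\psi}$ and once for the system $(F_{\phi})_{\phi}$. Together with \eqref{eqn:thetabound} and Lemma \ref{lem:cusp}, this yields
\begin{align*}
\sum_{\psi \in \BB_{2n}} |c_Y(\phi,\psi)|^2 & \leq \|1_Y \Theta_j F_{\phi}\|^2 \ll_{\e} n^{\e} Y^{-1/2},	\\
\sum_{\phi \in \BB_n} |c_Y(\phi,\psi)|^2 & \leq \|1_Y \Theta_j E_{\psi,j}\|^2 \ll Y^{1/2}.
\end{align*}
Hence by H\"{o}lder's inequality,
\begin{align*}
\sum_{\phi} \Big(\sum_{\psi} L_{\psi} |c_Y(\phi,\psi)|^2\Big)^r & \leq \sum_{\phi} \Big(\sum_{\psi} |c_Y(\phi,\psi)|^2\Big)^{r - 1} \sum_{\psi} L_{\psi}^r |c_Y(\phi,\psi)|^2	\\
& \ll_{r,\e} n^{\e} Y^{1 - \frac{r}{2}} \sum_{\psi} L_{\psi}^r.
\end{align*}
The $2r$-th root of the left-hand side is a seminorm of the matrix $c_Y$, and $\sum_Y Y^{(1 - r/2)/(2r)}$ converges because $r > 2$. The triangle inequality and \eqref{eqn:Mbound} therefore give $\sum_{\phi} M(\phi)^r \ll_{r,\e} n^{\e} \sum_{\psi} L_{\psi}^r$. By Lemma \ref{lem:Eichler}, this is the stated bound.
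\end{proof}

\section{Proofs of Theorems \ref{thm:individual}, \ref{thm:moment}, and \ref{thm:comparison}}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
By \eqref{eqn:En} and Proposition \ref{prop:decoupling},
\[\sum_{\Phi \in \EE_n} \|\Phi\|_4^{8r} \ll_{r,\e} n^{\e} \Big(\sum_{\phi \in \BB_n} M(\phi)^r\Big)^2.\]
It remains to apply Proposition \ref{prop:theta}.
\end{proof}

Our last input is a cubic moment bound of the kind introduced by Conrey and Iwaniec \cite{CI00}. Its analogue in level $1$ is due to Peng \cite{Pen01}.

\begin{lemma}[Ganguly--Humphries--Lin--Nunes {\cite[Theorem 11.1]{GHLN24}}]
\label{lem:cubic}
For every positive even integer $\kappa$, we have that
\[\sum_{g \in \BB_{\kappa}^{\ast}(2)} \frac{L\left(\frac{1}{2},g\right)^3}{L(1,\ad g)} \ll_{\e} \kappa^{1 + \e}.\]
\end{lemma}

This is the case $q_1 = 1$, $q_2 = 2$, $T = \kappa$, and $U = 1$ of the cited theorem, whose proof is presented there as a modification of the one for cusp forms on $\mathrm{GL}_3$. The standard bound $L(1,\ad g) \ll_{\e} \kappa^{\e}$ allows us to remove the denominator.

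\begin{proof}[Proof of Theorem \ref{thm:moment}]
Take $r = 3$ in Theorem \ref{thm:comparison} and apply Lemma \ref{lem:cubic} with $\kappa = 2n + 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:individual}]
Part (1) follows from Theorem \ref{thm:moment} upon retaining a single term. For part (2), write $\Phi = \Phi_{u,\phi}$ with $\|u\| = 1$ and $\phi \in \BB_n$. Proposition \ref{prop:theta} with $r = 3$ and Lemma \ref{lem:cubic} give $M(\phi) \ll_{\e} n^{1/3 + \e}$, while $M(u) \leq n + 1$ by \eqref{eqn:Mtrivial}. Proposition \ref{prop:decoupling} now gives $\|\Phi\|_4^4 \ll_{\e} n^{2/3 + \e}$.
\end{proof}

\end{document}
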